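\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\numberwithin{equation}{section}

\newcommand{\IW}{{}^IW}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\A}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Id}{\mathrm I}

\title{Frobenius splitting in the Ekedahl--Oort stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
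For an abelian type Shimura variety in characteristic $p\geq 7$, we determine where the closure of an Ekedahl--Oort stratum is normal and locally Frobenius split. This locus is given by an explicit condition in the Weyl group, with no hypothesis on canonical covers. Along it, the closure has the singularities of a Schubert variety, so it is Cohen--Macaulay and strongly $F$-regular. The same condition characterizes rational singularities in codimension less than $p/2$. We also show that a normal closure need not be Cohen--Macaulay, and that Cohen--Macaulayness depends on $p$.
\end{abstract}

\maketitle

\renewcommand{\thesubsection}{I.\arabic{subsection}}
\section*{Introduction}

\subsection{Motivation}
Let $S$ be the geometric special fiber of an abelian type Shimura variety at a prime $p$ of good reduction, and let $S=\bigcup_{w\in\IW}S_w$ be its Ekedahl--Oort (EO) stratification. The strata are smooth, but their closures are usually singular. Koskivirta \cite{Ko} described the normalization of $\overline S_w$ by means of a \emph{canonical parabolic} $P_w$. Koskivirta, La Porta and Reppen then proved that the following are equivalent for an open union of strata $U\subseteq\overline S_w$, and that they force $U$ to be Cohen--Macaulay \cite[Theorem A]{KLR}:
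\begin{enumerate}
\item the canonical $P_w$-torsor $\Ical_w$ extends zip-theoretically to $U$;
\item $U$ is $w$-bounded and admits a separating canonical cover;
\item $U$ is normal and admits a separating canonical cover.
\end{enumerate}
The hypothesis on covers is restrictive: it can fail when $U$ is smooth. It is also hard to test. For unions of two adjacent strata, Koskivirta and La Porta \cite{KL} gave an algorithm, and deduced that the answer depends on $p$ only through the action of Frobenius on the root datum.

One would like a criterion of this kind in every codimension, with no reference to covers. For normality or Cohen--Macaulayness alone, none holds for all $p$. In \S\ref{sec-example} we exhibit, for each $r\geq 3$, a closed stratum for $\mathrm{GL}_{2r}$ which is always normal, but is Cohen--Macaulay exactly when $p\leq r$. For $r=2$ it is normal exactly when $p=2$. We prove that a complete criterion does exist once normality is paired with Frobenius splitting.

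\subsection{A heuristic: enlarging the canonical parabolic}\label{intro-heuristic}
The parabolic $P_w$ is useful because the closed stratum of $w$ in the corresponding flag space is birational to $\overline S_w$ and has Schubert singularities. It is the smallest parabolic with these two properties. We use the largest one, which modifies $\overline S_w$ least.

Let $I$ be the type of the Hodge parabolic, viewed as a set of simple reflections. Let $\varphi\colon W_I\to W$ be the twisted Frobenius (\S\ref{sec-setup}). The type $I_w$ of $P_w$ is the largest $K\subseteq I$ with $w\varphi(K)w^{-1}=K$. Let $J_w\supseteq I_w$ be the largest $K\subseteq I$ such that every $s\in K$ satisfies
\[
w\varphi(s)<w\qquad\text{or}\qquad w\varphi(s)w^{-1}\in K.
\]
We call $P_{J_w}$ the \emph{saturated parabolic} of $w$. Suppose that $S_x\subseteq\overline S_w$. We say that $x$ is \emph{$K$-separated in $w$} if
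\begin{enumerate}
\item[(S1)] $I_x\subseteq K$;
\item[(S2)] $sx\not\leq w$ for all $s\in I\setminus K$;
\item[(S3)] $u^{-1}x\varphi(u)\not\leq w_{0,K}\,w$ for all $u\in W_I\setminus W_K$.
\end{enumerate}
Here $\leq$ is the Bruhat order and $w_{0,K}$ is the longest element of $W_K$. When $K=J_w$, we simply say that $x$ is \emph{separated in $w$}.

\subsection{Main results for Shimura varieties}
As in \cite{KLR}, an object on $S$ is \emph{zip-theoretic} if it is pulled back from the stack of $G$-zips. Our first result holds for every $p$.

\begin{theoremintro}[Theorem \ref{thm-sep}]\label{thmA}
Let $U\subseteq\overline S_w$ be an open union of EO-strata. The following are equivalent.
\begin{enumerate}
\item The subtorsor $\Ical_wP_{J_w}$ of the Hodge torsor extends zip-theoretically to $U$.
\item For every stratum $S_x\subseteq U$, the element $x$ is separated in $w$.
\end{enumerate}
In this case $U$ is, along each $S_x$, smoothly equivalent to the Schubert variety $\overline{PwB}$ at $x$. In particular, $U$ is normal and Cohen--Macaulay.
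\end{theoremintro}

The same statement holds with $I_w$ in place of $J_w$, which makes the conditions of \cite[Theorem A]{KLR} decidable in every codimension. Those conditions imply ours, and the implication is strict: the non-ordinary locus of $\mathcal A_g$, $g\geq2$, has $J_w=I$ but is not $w$-bounded. Our main theorem is a converse to Theorem \ref{thmA}.

\begin{theoremintro}[Theorem \ref{thm-main}]\label{thmB}
Assume $p\geq7$. The conditions of Theorem \ref{thmA} are equivalent to each of the following.
\begin{enumerate}
\setcounter{enumi}{2}
\item The scheme $U$ is normal and locally Frobenius split.
\item The scheme $U$ is strongly $F$-regular.
\end{enumerate}
\end{theoremintro}

For example, take $S=\mathcal A_g$. Then $I_{\mathrm{id}}=I$, so (S1) at the superspecial stratum forces $J_w=I$. Hence, for $p\geq 7$, the $g+1$ loci $\{a\text{-number}\geq i\}$ are the only closed EO-strata which are normal and locally Frobenius split.

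Set $\kappa=1$ if all simple factors have type $\mathsf A$ or $\mathsf D$, and $\kappa=2$ otherwise.

\begin{theoremintro}[\S\ref{sec-rational}]\label{thmC}
Let $S_x$ have codimension $d$ in $\overline S_w$. Assume that $p$ is odd and $p>\kappa d$. Then $\overline S_w$ has rational singularities at the generic points of $S_x$ if and only if $x$ is separated in $w$.
\end{theoremintro}

By \S\ref{sec-example}, Theorem \ref{thmB} is false for $p=2$, and a bound linear in $d$ is necessary in Theorem \ref{thmC}. We do not settle Theorem \ref{thmB} for $p=3,5$, and we do not classify the normal points which are not Frobenius split.

\subsection{Method}
Since Frobenius has zero differential, a stratum agrees with a Schubert variety on Frobenius neighborhoods. This idea goes back to Ekedahl and van der Geer \cite{EvdG}. The Schubert variety depends on the point, so $\overline S_w$ behaves like the envelope of a family of Schubert varieties.

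We show that a whole curve of them passes through any normal point which is not separated. Let $f_\tau$ be an equation of the member with parameter $\tau$. A Frobenius splitting $\psi$ sends $f_\tau^{p-1}\partial_\tau f_\tau$ to a function vanishing to order $p-1$ along the locus of contact. The coefficient of $\tau^{p-1}$ in $f_\tau^{p-1}\partial_\tau f_\tau$ is the $p$-th power of $\partial_\tau f_\tau|_{\tau=0}$, and $\psi$ extracts its $p$-th root. So this derivative is a combination of functions with high order of vanishing. After moving to a suitable point it is a polynomial of degree at most three, which gives a contradiction.

\subsection{Outline}
In \S\ref{sec-example} we work out the example. In \S\ref{sec-review} we recall what we need on $G$-zips. In \S\ref{sec-sat} we prove Theorem \ref{thmA}, for arbitrary zip data. In \S\ref{sec-frob} we study normal points which are not separated. In \S\ref{sec-mild} we find the suitable points mentioned above. In \S\ref{sec-sing} we prove Theorems \ref{thmB} and \ref{thmC}.

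\section*{Notation}
Varieties are defined over $k=\overline{\mathbb F}_p$, and points are closed unless stated otherwise. We write $\Id(V)$ for the ideal of a subvariety $V$, $\m_g$ for the maximal ideal of a point $g$, and $\m_g^{[p]}$ for the ideal generated by the $p$-th powers of its elements.

An additive map $\psi\colon A\to A$ is \emph{$p^{-1}$-linear} if $\psi(a^pb)=a\psi(b)$. It is a \emph{splitting} if moreover $\psi(1)=1$. A variety is \emph{locally Frobenius split} if its local rings have splittings. By \emph{rational singularities} we mean pseudo-rational local rings in the sense of \cite{LT}. Strongly $F$-regular local rings are normal, Cohen--Macaulay and split, and they have rational singularities \cite{Sm}.

For a set $K$ of simple reflections, $P_K$ and $L_K$ are the standard parabolic and Levi subgroups, and ${}^KW$ is the set of shortest representatives of $W_K\backslash W$. We write $P_s=P_{\{s\}}$ and $L_s=L_{\{s\}}$.

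\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}

\section{A simple example}\label{sec-example}

Let $G=\mathrm{GL}_{2r}$, $r\geq2$, with signature $(r,r)$. This is the case of a unitary Shimura variety at a split prime. In the conventions of \S\ref{sec-setup}, $P=Q$ is block upper triangular and $\varphi(a,b)=(b^{(p)},a^{(p)})$. The zip group acts on the lower left block $z$ of $g\in G$ by $z\mapsto bz(b^{(p)})^{-1}$; this block is the Hasse--Witt matrix. Put
\[
N=\{z\mid \operatorname{rk}z\leq1,\ zz^{(p)}=0\}=\Big\{v\,{}^t\lambda\ \Big|\ \sum\lambda_iv_i^p=0\Big\}.
\]
The preimage $Y$ of $N$ in $G$ is closed, irreducible and stable under the zip group, so it is the closure of a stratum $w$. The map $Y\to N$ is smooth and surjective. The vertex corresponds to the stratum $x=\mathrm{id}$, of codimension $2r-2$.

\begin{proposition}\label{prop-example}
We have the following.
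\begin{enumerate}
\item $Y$ is normal if and only if $r\geq3$ or $p=2$.
\item $Y$ is Cohen--Macaulay if and only if $p\leq r$. It then has rational singularities.
\item If $r=p=2$, then $Y$ is strongly $F$-regular.
\end{enumerate}
\end{proposition}

\begin{proof}
The variety $N$ is the cone over a smooth divisor $D\subseteq\mathbb P^{r-1}\times\mathbb P^{r-1}$ of bidegree $(p,1)$. (This divisor was used by Lauritzen and Rao \cite{LR} to contradict Kodaira vanishing.) The Segre cone is Cohen--Macaulay of dimension $2r-1$. Hence
\[
H^i_\m(k[N])=\bigoplus_{j\in\mathbb Z}H^i\big(\mathbb P^{r-1}\times\mathbb P^{r-1},\Ocal(j-p,j-1)\big),\qquad 1\leq i\leq 2r-3.
\]
A summand is nonzero exactly when $i=r-1$ and $1\leq j\leq p-r$. So $k[N]$ is Cohen--Macaulay if $p\leq r$, and has depth $r-1$ otherwise. Serre's criterion gives (1). For $j\geq 0$ we also have $H^{2r-2}(\Ocal(j-p,j-1))=0$, whence $H^{2r-3}(D,\Ocal(j,j))=0$. Thus the blow-up of the vertex is a rational resolution when $p\leq r$. If $r=p=2$, then $D$ is a twisted cubic and $N$ is a normal toric surface.
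\end{proof}

Conditions (S1)--(S3) do not involve $p$. By Theorem \ref{thmA} applied with $p>r$, the element $\mathrm{id}$ is therefore never separated in $w$. This justifies the comments following Theorem \ref{thmC}.

\section{Review of $G$-zips}\label{sec-review}

\subsection{Setup}\label{sec-setup}
Let $(G,P,Q,L,M)$ be a zip datum with frame $(B,T,z)$, as in \cite[\S2.1]{KLR}. We write $G$ for $G_k$. We translate everything on the right by $z$. Then $P=P_I$ and $Q$ both contain $B$, and the isogeny $\varphi\colon L\to M$ is Frobenius followed by conjugation by $z^{-1}$. It maps $T$ to $T$ and $B\cap L$ to $B\cap M$, so it sends $I$ to a set of simple reflections. For $l\in L$ and $g\in G$, put
\[
l*g=lg\varphi(l)^{-1}.
\]

For $K\subseteq I$, let $E_K\subseteq P_K\times P_{\varphi(K)}$ be the group of pairs whose Levi components correspond under $\varphi$. It acts on $G$ by $(a,b)g=agb^{-1}$. By \cite[\S\S5--7]{PWZ}, its orbits are
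\begin{equation}\label{eq-orbit}
E_Kv=L_K*BvB,\qquad v\in{}^KW,
\end{equation}
and $\dim E_Kv=\dim P_K+\ell(v)$. Write $E=E_I$ and $G_v=Ev$. The stack of $G$-zips is $\Xcal=[E\backslash G]$.

An abelian type Shimura variety has a smooth surjection $S\to\Xcal$ whose fibers are the EO-strata (\cite{SZ}, see \cite[Introduction]{KLR}). In that case $G$ has classical type and $P$ comes from a minuscule cocharacter. Normality, Cohen--Macaulayness, local splitting and strong $F$-regularity are local in the smooth topology, so we may study them on $G$.

\subsection{Flag spaces}
Fix $w\in\IW$ for the rest of the paper, and put
\[
Z=\overline{BwB},\qquad X_K=\overline{P_KwB}=L_KZ,\qquad Y_K=\overline{E_Kw}=L_K*Z.
\]
We have $\dim X_K=\dim Y_K$. Write $X=X_I$ and $Y=Y_I=\overline G_w$. The letter $x$ always denotes an element of $\IW$ lying in $Y$.

For $K'\subseteq K\subseteq I$ there are proper surjections
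\begin{align*}
\rho_{K',K}&\colon L_K\times^{L_K\cap P_{K'}}X_{K'}\to X_K,& (l,g)&\mapsto lg,\\
\pi_{K',K}&\colon L_K\times^{L_K\cap P_{K'}}Y_{K'}\to Y_K,& (l,g)&\mapsto l*g.
\end{align*}
The first is birational, since $w\in\IW$. Let $\Omega\subseteq L_K$ be the unipotent radical opposite to $L_K\cap P_{K'}$. Then $\Omega\times X_{K'}$ and $\Omega\times Y_{K'}$ are open in the two sources.

The source of $\pi_K=\pi_{K,I}$ is the closed flag stratum $\overline{\mathcal F}{}^{(P_K)}_w$ of \cite{KLR}, pulled back to $G$. Its fiber over $x$ is the scheme
\[
\Phi_K=\{l\in L/(L\cap P_K)\mid l^{-1}*x\in Y_K\}.
\]
We use the following facts.

\begin{proposition}[{\cite[\S2.2, especially 2.5, 2.15, 2.16]{KLR}}]\label{prop-known}
Let $v\in\IW$ and $K\subseteq I$.
\begin{enumerate}
\item $L_{I_v}$ is the largest subgroup $H\subseteq L$ with $v\varphi(H)v^{-1}=H$.
\item The map $L\times^{L\cap P_K}E_Kv\to G$ is finite \'etale onto $G_v$. It is an isomorphism onto $G_v$ if $I_v\subseteq K$.
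\item A parabolic subgroup of $P$ containing the first projection of the group scheme $\operatorname{Stab}_E(v)$ contains $P_{I_v}$.
\end{enumerate}
\end{proposition}

Applying (2) to the zip datum of $E_K$, we see that $\pi_{K',K}$ is birational when $I_w\subseteq K'$.

\subsection{Schubert varieties}
Schubert varieties are normal, are split compatibly with their Schubert subvarieties, and are cut out scheme-theoretically by sections of any ample line bundle on the flag variety \cite[Chapters 2--3]{BK}. They are strongly $F$-regular \cite{LRT}.

\begin{lemma}\label{lem-schubert}
Assume $x\leq w$, and let $K'\subseteq K\subseteq I$. The following are equivalent.
\begin{enumerate}
\item $\rho_{K',K}$ is unramified at $(1,x)$.
\item $sx\not\leq w$ for all $s\in K\setminus K'$.
\item $\rho_{K',K}$ is an isomorphism over a neighborhood of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fiber over $x$ is $\{l\mid l^{-1}x\in X_{K'}\}$. Since $x^{-1}(B\cap L)x\subseteq B$, it is a union of Schubert varieties of $L_K/(L_K\cap P_{K'})$. So it is connected, and it is a single point exactly when it contains no $s\in K\setminus K'$. For such $s$ we have $sx\in{}^{K'}W$, so $sx\in X_{K'}$ means $sx\leq w$. Thus (1) implies (2), and (2) implies (3) by Zariski's main theorem. Clearly (3) implies (1).
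\end{proof}

\section{The saturated parabolic}\label{sec-sat}

\subsection{Admissible subsets}
For $K\subseteq I$, the group $\{l\in L_K\mid X_K\varphi(l)=X_K\}$ is a standard parabolic of $L_K$. Denote its type by $K^\flat$. Then
\[
Y_{K^\flat}\subseteq X_K.
\]
We have $s\in K^\flat$ exactly when $s\in K$ and $w\varphi(s)\in X_K$. By Deodhar's lemma, either $w\varphi(s)\in{}^KW$ or $w\varphi(s)w^{-1}\in K$. Hence
\[
K^\flat=\{s\in K\mid w\varphi(s)<w\ \text{ or }\ w\varphi(s)w^{-1}\in K\}.
\]
So $K\mapsto K^\flat$ is monotone, and the sequence $I\supseteq I^\flat\supseteq I^{\flat\flat}\supseteq\cdots$ stabilizes at $J_w$.

\begin{definition}
A subset $K\subseteq I$ is \emph{admissible} if $I_w\subseteq K$ and $K^\flat=K$.
\end{definition}

The smallest admissible subset is $I_w$ and the largest is $J_w$. If $K$ is admissible, then $\pi_K$ is birational, and $Y_K=X_K$ by dimension.

\begin{lemma}\label{lem-components}
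Let $K$ be admissible. Every connected component of $\Phi_K$ contains a point $mu$ with $m\in L_{I_x}$, $u\in W_I$ and $u^{-1}x\varphi(u)\leq w_{0,K}w$.
\end{lemma}

\begin{proof}
Put $F(l)=x\varphi(l)x^{-1}$, and let $\Phi^0$ be a component. For a Levi subgroup $T\subseteq L'\subseteq L$, the image $\Sigma(L')$ of $L'W_I$ in $L/(L\cap P_K)$ is closed. Choose $L'$ minimal such that $\Sigma(L')$ meets $\Phi^0$. Let $H$ be the identity component of $\{t\in T\mid t^{-1}F(t)\in Z(L')\}$. By Lang's theorem, it has the same dimension as the center $Z(L')$. For $t\in H$ and $l\in L'u$ we have
\[
(tl)^{-1}*x=\big(u^{-1}t^{-1}F(t)u\big)\,(l^{-1}*x).
\]
So $H$ acts on $\Phi^0\cap\Sigma(L')$, and has a fixed point there. This point lies in $\Sigma(L'')$, where $L''$ is the centralizer of $H$ in $L'$. By minimality, $H=Z(L')^\circ$. It follows that $F(H)=H$, hence $F(L')=L'$. By Proposition \ref{prop-known}(1), $L'\subseteq L_{I_x}$.

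Thus $\Phi^0$ contains some $mu$, and we may take $u$ shortest in $W_{I_x}u$. The closed set
\[
\{m'\in L_{I_x}\mid u^{-1}m'x\varphi(u)\in X_K\}
\]
contains $m^{-1}F(m)$. It is stable on both sides under $B'=B\cap L_{I_x}$, because $u^{-1}B'u\subseteq B\cap L$ and $F(B')=B'$. So it contains $1$, as required.
\end{proof}

\subsection{Extending the torsor}

\begin{theorem}[cf.\ Theorem \ref{thmA}]\label{thm-sep}
Let $K$ be admissible. The following are equivalent.
\begin{enumerate}
\item The subtorsor $\Ical_wP_K$ of the Hodge torsor extends to a neighborhood of $x$ in $[E\backslash Y]$.
\item $\pi_K$ is an isomorphism over a neighborhood of $x$.
\item $x$ is $K$-separated in $w$.
\item $Y$ is normal at $x$, we have $x\leq w$, and \textup{(S2)} holds.
\end{enumerate}
In this case $\Ocal_{Y,x}\cong\Ocal_{X,x}$, so $Y$ is strongly $F$-regular at $x$.
\end{theorem}

\begin{proof}
An extension as in (1) is a section of the flag space which inverts $\pi_K$ over $G_w$. By density it takes values in the closed flag stratum and inverts $\pi_K$ everywhere. So (1) and (2) are equivalent. Since $\pi_K$ is proper and birational, (2) says that $\Phi_K$ is a reduced point.

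The base point $1$ lies in $\Phi_K$ exactly when $x\leq w$. In that case $\pi_K$ and $\rho_{K,I}$, viewed as maps $\Omega\times X_K\to G$, have the same differential at $(1,x)$. By Lemma \ref{lem-schubert}, $1$ is then a reduced isolated point of $\Phi_K$ if and only if (S2) holds.

Assume (2). The group scheme $\operatorname{Stab}_E(x)$ fixes the unique point $l$ of $\Phi_K$, so it projects into $lP_Kl^{-1}$. Proposition \ref{prop-known}(3) gives $l=1$ and (S1). Hence $x\leq w$ and (S2) holds. Condition (S3) says that no $u\in W_I\setminus W_K$ lies in $\Phi_K$, so it holds too. Both $\pi_K$ and $\rho_{K,I}$ are local isomorphisms at $(1,x)$, whence $\Ocal_{Y,x}\cong\Ocal_{X,x}$. This proves (3), (4) and the last assertion.

Conversely, under (3) or (4), the fiber $\Phi_K$ is connected and contains $1$. Under (3) this follows from Lemma \ref{lem-components}, (S1) and (S3). Under (4) it follows from Zariski's main theorem. Then (S2) gives (2).
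\end{proof}

\section{Frobenius neighborhoods}\label{sec-frob}

From now on, $G$ has classical type, $P$ comes from a minuscule cocharacter, and $p$ is odd.

\subsection{Splitting ideals}
For a closed subvariety $V\subseteq G$ and $g\in V$, set
\[
\s(V,g)=\{f\in\Ocal_{G,g}\mid \psi(f|_V)(g)=0\text{ for all $p^{-1}$-linear }\psi\colon\Ocal_{V,g}\to\Ocal_{V,g}\}.
\]
This is the preimage of the first splitting ideal of \cite{AE}. It contains $\Id(V)+\m_g^{[p]}$, with equality if $V$ is smooth at $g$. The sheaf of $p^{-1}$-linear maps is compatible with \'etale maps and with products. Hence the splitting ideal is compatible with \'etale maps. For $\Omega$ smooth, that of $\Omega\times V$ is generated by that of $V$ and by the $p$-th powers of local coordinates on $\Omega$.

\begin{lemma}\label{lem-compare}
Let $K\subseteq I$, $l\in L_K$ and $X'=X_K\varphi(l)^{-1}$.
\begin{enumerate}
\item If $g\in l*BwB$, then $\Id(Y_K)+\m_g^{[p]}=\Id(X')+\m_g^{[p]}$.
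\item If $g\in l*Z$, then $\Id(X')\subseteq\s(Y_K,g)$ and $\Id(Y_K)\subseteq\s(X',g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $l=1$. Let $\Omega\subseteq L_K$ be the unipotent radical opposite to $B\cap L_K$. The maps $(a,h)\mapsto ah$ and $(a,h)\mapsto a*h$ on $\Omega\times BwB$ agree modulo $\m_{(1,g)}^{[p]}$. The first is an open immersion into $X_K$. So the second is unramified at $(1,g)$, and hence is \'etale to the smooth orbit $E_Kw$, which has the same dimension. This gives (1).

Let $f\in\Id(X')$, and let $\psi$ be $p^{-1}$-linear on $Y_K$ near $g\in Z$. By (1), $\psi(f)$ vanishes on $BwB$, hence at $g$. The other inclusion is symmetric.
\end{proof}

\begin{lemma}\label{lem-sections}
Let $V=\overline{BvB}$, and let $\mathcal L$ be the globally generated line bundle on $B\backslash G$ attached to a dominant weight $\lambda$. Assume $\langle\lambda,\beta^\vee\rangle\leq p-1$ for all roots $\beta$. Then a nonzero section of $\mathcal L$ on $B\backslash V$ lies in $\s(V,g)\mathcal L$ for no $g\in V$.
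\end{lemma}

\begin{proof}
We may work on $V_0=B\backslash V$. The offending pairs $([\sigma],g)$ form a closed $B$-stable subset of $\mathbb PH^0(V_0,\mathcal L)\times V_0$. If it is nonempty, it has a fixed point, so we may assume that $\sigma$ is a $B$-eigenvector. By Chevalley's formula, $\operatorname{div}\sigma$ is a sum of Schubert divisors with multiplicities of the form $\langle\lambda,\beta^\vee\rangle\leq p-1$. Let $\psi$ be a splitting of $V_0$ compatible with these divisors. Then, in a local trivialization, $f\mapsto\psi(f/\sigma)$ preserves regular functions. It sends $\sigma$ to $1$, a contradiction.
\end{proof}

\begin{corollary}\label{cor-rigid}
Let $V,V'$ be right translates of closures of $B\times B$-orbits, and let $g\in V$. If $\Id(V')\subseteq\s(V,g)$, then $V\subseteq V'$.
\end{corollary}

\begin{proof}
By Deodhar's criterion, the Bruhat order is detected on the maximal parabolic quotients. So the set $V'$ is cut out by sections of fundamental line bundles. Fundamental weights of classical groups satisfy $\langle\lambda,\beta^\vee\rangle\leq2$. By Lemma \ref{lem-sections}, these sections vanish on $V$.
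\end{proof}

\subsection{Split points}

\begin{proposition}\label{prop-bruhat}
If $\Ocal_{Y,x}$ is split, then $x\leq w$.
\end{proposition}

\begin{proof}
Let $\psi_0$ be a splitting of the local ring of $Y$ at the generic point of $G_x$, with maximal ideal $\p$. Take $j$ maximal with $\psi_0(\p^j)\not\subseteq\p$, and $a\in\p^j$ with $\psi_0(a)\notin\p$. Then $\psi=\psi_0(a\,\cdot\,)$ preserves $\p$ and induces a nonzero $p^{-1}$-linear map on $k(G_x)$. At a general point $g$ of the smooth variety $G_x$, the induced map generates all $p^{-1}$-linear maps by premultiplication. Hence $\s(Y,g)\subseteq\s(\overline G_x,g)$. By homogeneity this holds at $g=x$.

Choose $l\in L$ with $x\in l*Z$. Apply Lemma \ref{lem-compare}(2) to $w$, and Lemma \ref{lem-compare}(1) to $x$ in place of $w$. We get
\[
\Id(X\varphi(l)^{-1})\subseteq\s(Y,x)\subseteq\s(\overline G_x,x)=\s(\overline{PxB},x).
\]
By Corollary \ref{cor-rigid}, the set $\{g\in G\mid \overline{PxB}\,g\subseteq X\}$ is nonempty. It is closed and $B\times B$-stable, so it contains $1$.
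\end{proof}

\subsection{Normal points}

\begin{proposition}\label{prop-fiber}
Assume that $Y$ is normal at $x$ and that $x$ is not separated in $w$. Then $\Phi_{I^\flat}$ is connected of positive dimension.
\end{proposition}

\begin{proof}
Connectedness is Zariski's main theorem. Suppose that $\Phi_{I^\flat}$ is a point. Then $\pi_{I^\flat}$ is an isomorphism over $x$. By Proposition \ref{prop-known}(3) the point is $1$, so $x\in Y_{I^\flat}\subseteq X$ and $x\leq w$.

Put $K_0=I$ and $K_{i+1}=K_i^\flat$. Write $X_i,Y_i$ for $X_{K_i},Y_{K_i}$, and $\pi_i,\rho_i$ for the maps attached to $K_{i+1}\subseteq K_i$. All splitting ideals below are taken at $x$. We prove by induction:
\[
(a_i)\quad \pi_i\text{ is an isomorphism over }x,\qquad\qquad (b_i)\quad \s(Y_i)\subseteq\s(X_i).
\]
We know $(a_0)$. The multiplication map $\Omega\times Y_1\to X$ agrees with $\pi_0$ modulo $\m_{(1,x)}^{[p]}$, so it is unramified at $(1,x)$. Source and target are irreducible of the same dimension and $X$ is normal, so it is \'etale there. Hence $\s(Y_0)$ and $\s(X_0)$ are both the preimage of the splitting ideal of $\Omega\times Y_1$. This gives $(b_0)$.

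Assume $(a_i)$ and $(b_i)$. We first claim that
\begin{equation}\label{eq-level}
sx\not\leq w\qquad\text{for all }s\in K_i\setminus K_{i+1}.
\end{equation}
Otherwise $P_sx\subseteq Z\subseteq Y_{i+1}$. The fiber of $\pi_i$ over $x$ then contains the Frobenius neighborhood of $1$ in the line $P_s/B$, contradicting $(a_i)$.

By Lemma \ref{lem-schubert}, $\rho_i$ is also an isomorphism over $x$. So near $x$, the varieties $Y_i$ and $X_i$ are products of $Y_{i+1}$ and $X_{i+1}$ with a smooth factor. In particular $Y_{i+1}$ is normal at $x$. Using $(b_i)$ and Lemma \ref{lem-compare}(2), we find
\[
\s(Y_{i+1})=\s(Y_i)+\Id(Y_{i+1})\subseteq\s(X_i)+\s(X_{i+1})=\s(X_{i+1}).
\]
This is $(b_{i+1})$. Now let $l\in L_{K_{i+1}}$ satisfy $x\in l*Z$. Then
\[
\Id(X_{i+1}\varphi(l)^{-1})\subseteq\s(Y_{i+1})\subseteq\s(X_{i+1}).
\]
By Corollary \ref{cor-rigid}, $\varphi(l)$ stabilizes $X_{i+1}$, that is, $l\in P_{K_{i+2}}$. Every point of the fiber of $\pi_{i+1}$ over $x$ is represented by such an $l$. So this fiber is a point, and normality gives $(a_{i+1})$.

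Thus \eqref{eq-level} holds for all $i$, which is (S2) for $J_w$. By Theorem \ref{thm-sep}, $x$ is separated in $w$, a contradiction.
\end{proof}

The next lemma replaces this fiber, which may be complicated, by a line attached to a simple root.

\begin{lemma}\label{lem-line}
For all but finitely many $l\in\Phi_{I^\flat}$, there exist $q\in L_{I^\flat}*(l^{-1}*x)$ and $s\in I\setminus I^\flat$ with the following property. For all $a\in L_s$ and $b\in B$, there is $l'\in L$ such that
\begin{equation}\label{eq-contact}
qb\,\varphi(a)^{-1}\in l'*Z\qquad\text{and}\qquad X\varphi(l')^{-1}=X\varphi(a)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The point $l^{-1}*x$ lies in an orbit $E_{I^\flat}v\subseteq Y_{I^\flat}$ with $v\in{}^{I^\flat}W$. By Proposition \ref{prop-known}(2), we have $v\in\IW$ for only finitely many $l$. For the others, $sv<v$ for some $s\in I\setminus I^\flat$. By \eqref{eq-orbit} we can choose $q\in BvB$. Then
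\[
a^{-1}qb\in P_svB\subseteq\overline{BvB}\subseteq Y_{I^\flat}.
\]
So $a^{-1}qb\in l_1*Z$ for some $l_1\in L_{I^\flat}$. Take $l'=al_1$.
\end{proof}

\section{Mild points of Schubert varieties}\label{sec-mild}

This section concerns only $X=\overline{PwB}$.

\subsection{Definition and a criterion}

\begin{definition}
For $g\in X$, let $\cc(g)\subseteq\Ocal_{X,g}$ be the ideal generated by the functions $f$ with the following property: there is an irreducible subvariety $V\subseteq X$ through $g$ such that $f\in\m_{h}^6\Ocal_{X,h}$ for general $h\in V$. We call $g$ \emph{mild} if every left-invariant derivation $\xi$ of $G$ with $\xi\Id(X)|_X\subseteq\cc(g)$ preserves $\Id(X)$.
\end{definition}

We have $\m_g^6\subseteq\cc(g)$, with equality at smooth points. The set of mild points is stable under $P$ on the left, and under the stabilizer of $X$ on the right.

The variety $P\backslash G$ is a product of Grassmannians, quadrics, Lagrangian Grassmannians and spinor varieties. Let $\Ocal(1)$ be the product of their ample generators. For $y\in\IW$, let $\sigma_y$ be the extremal section of $\Ocal(1)$ which is nonzero at $y$. Its nonvanishing locus is the standard chart $\A_y$, a vector space with origin $y$. We recall four standard features of these charts:
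\begin{itemize}
\item a cocharacter of $T$ acts on $\A_y$ by scalars;
\item linear forms on $\A_y$ have the form $\sigma/\sigma_y$, with $\sigma$ a section of $\Ocal(1)$;
\item $\operatorname{Lie}G$ acts by polynomial vector fields of degree at most $2$;
\item the Schubert cell of $y$ is a linear subspace $\A'_y$.
\end{itemize}
Let $\deg_y\sigma_w$ be the degree of the homogeneous polynomial $\sigma_w/\sigma_y$.

Say that a cone $\Ccal$ has \emph{exponent $e$} if every arc through its vertex lifts, after a finite base change, to an arc through $0$ along some dominant map $\phi\colon\A^m\to\Ccal$ given by forms of degree $e$.

\begin{lemma}\label{lem-mild}
Let $y\in\IW$, $y\leq w$. Then $y$ is mild in each of the following cases.
\begin{enumerate}
\item $X$ is smooth at $y$.
\item In $\A_y$ we have $P\backslash X=\A'_y\times\Ccal$, where $\Ccal$ is a cone of exponent $e\in\{2,3\}$ whose ideal is generated in degrees $\leq2$, and $e\deg_y\sigma_w\leq5$.
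\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\xi\Id(X)|_X\subseteq\cc(y)$. In case (1), $P\backslash X$ is a smooth cone in $\A_y$, hence a linear subspace. If $f$ is a linear equation, then $\xi f|_X$ has degree at most $2$ and lies in $\m_y^6$. So it is zero.

In case (2), we have $X=P\times\A'_y\times\Ccal$ near $y$. Give weight $1$ to coordinates on $P\times\A'_y$ and weight $e$ to coordinates on $\Ccal$. We claim that elements of $\cc(y)$ have no term of weight less than $6$. Let $f$ vanish to order $6$ at the general points of a curve through $y$, and lift this curve along $\mathrm{id}\times\phi$. The source is smooth, so by semicontinuity the pullback of $f$ vanishes to order $6$ at the origin. Since $\phi^*$ is injective and multiplies degrees by $e$, the claim follows.

Let $\p$ be the ideal of $\overline{PyB}$ in $X$. If $f$ is an equation of degree at most $2$, then $\xi f|_X$ has degree at most $3$. Its terms have bidegrees $(i,j)$ with $i+j\leq3$ and $i+ej\geq6$, which forces $j\geq6/e$. Thus $\xi\Id(X)|_X\subseteq\p^{6/e}$ along $PyB$.

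The sections of $\Ocal(1)$ on $P\backslash X$ lying in $\p^{6/e}$ along the cell form a $B$-stable space. If it were nonzero, it would contain the unique $B$-eigenline, spanned by $\sigma_w$. This is impossible, since $\deg_y\sigma_w<6/e$. Therefore $\xi\sigma|_X=0$ for every section $\sigma$ of $\Ocal(1)$ vanishing on $X$. These sections generate $\Id(X)$.
\end{proof}

\begin{lemma}\label{lem-cones}
The following cones have ideals generated in degrees $\leq2$. Those in \textup{(1)}, \textup{(2)}, \textup{(3)}, and their products with vector spaces, have exponent $2$. Those in \textup{(4)} have exponent $3$.
\begin{enumerate}
\item An irreducible nondegenerate quadric cone.
\item The matrices of rank at most one.
\item The cone $\{v\wedge v'\mid v\in V,\ v'\in V'\}$, for vector spaces $V'\subseteq V$.
\item The matrices $(z_1\ z_2)$ of rank at most one with $z_1$ symmetric.
\end{enumerate}
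\end{lemma}

\begin{proof}
The equations are classical: a quadric, $2\times2$ minors, or Pl\"ucker relations and linear forms. After base change, a nonzero arc has the form $t^{ej}z(t)$ with $z(0)\neq0$ and $j>0$. By homogeneity it suffices to lift $z(t)$ to an arc.

In (1), let $\theta$ be the quadratic form and $\beta$ its polar form. Choose an isotropic $v_0$ with $\beta(v_0,z(0))\neq0$, and put $\phi(v)=\beta(v_0,v)v-\theta(v)v_0$. A unit multiple of $z(t)$ is a lift. In (2), write $z(t)=v\otimes\lambda$ with $v$ primitive over $k[[t]]$. In (4), the same factorization has the form $v\otimes(\mu v,\lambda)$, and we use $\phi(v,\lambda,\mu,\mu')=v\otimes(\mu v,\mu'\lambda)$. In (3), $z(t)$ defines a rank two direct summand of $V[[t]]$ which meets $V'[[t]]$. Choose a basis of it with one vector in $V'[[t]]$. For a vector space, square the coordinates.
\end{proof}

\subsection{Existence of mild points}
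Cones of the above kinds describe the generic singularities of these Schubert varieties \cite{BP}. We need them at slightly different points, and we compute them directly.

\begin{proposition}\label{prop-mild}
Let $s\in I$ and assume $sx\leq w$. There is $x'\in\IW$ with $x\leq x'$ and $sx'\leq w$, such that all points of a neighborhood of $x'$ in $X$ are mild.
\end{proposition}

\begin{proof}
We must choose $x'$ so that every $y\in\IW$ with $x'\leq y\leq w$ is mild. In the simple factors not containing $s$, take $x'$ equal to $w$. These factors contribute only to $\A'_y$, so we work in the factor containing $s$.

\smallskip
\emph{Quadrics.} Take $x'=x$. Here $P\backslash X$ is a linear space or a linear section of the quadric. In $\A_y$ it is either linear, or an irreducible quadric cone whose vertex contains $\A'_y$. Also $\deg_y\sigma_w\leq2$. So Lemma \ref{lem-mild} applies.

\smallskip
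\emph{Setup for the other cases.} Points of $P\backslash G$ are $r$-dimensional subspaces $C\subseteq k^n$, maximal isotropic with $n=2r$ in types $\mathsf C$ and $\mathsf D$. Let $D_\bullet$ be the flag fixed by $B$. An element $y\in\IW$ is a coordinate subspace $C_y$, which we write as a word of length $n$ in $0$ and $1$. Put $\nu_y(h)=\dim(C_y\cap D_h)$. Then $y\leq w$ means $\nu_y\geq\nu_w$.

In types $\mathsf C$ and $\mathsf D$, the letters in positions $h$ and $n+1-h$ are opposite, and every change of a word is made together with its mirror image. In type $\mathsf D$, the parity of $\nu_y(r)$ is fixed. There are two choices for $D_r$, and we take the one for which the $r$-th letter of $w$ is $1$.

The chart $\A_y$ consists of the graphs of linear maps $z$ from $C_y$ to the complementary coordinate subspace $C'_y$. The matrix $z$ is symmetric in type $\mathsf C$ and alternating in type $\mathsf D$. Let
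\[
z[h]\colon C_y\cap D_h\longrightarrow C'_y/(C'_y\cap D_h)
\]
be the induced map. Its kernel is the projection of $C\cap D_h$ to $C_y$. So $P\backslash X$ is the locus
\begin{equation}\label{eq-rank}
\operatorname{rk}z[h]\leq\nu_y(h)-\nu_w(h)\qquad\text{for all }h,
\end{equation}
and $\A'_y$ is the locus where all $z[h]$ vanish. In particular, $P\backslash X=\A'_y\times\Ccal_y$ for a cone $\Ccal_y$. It is enough to impose \eqref{eq-rank} when $w$ reads $10$ in positions $h,h+1$. The polynomial $\sigma_w/\sigma_y$ is a minor of $z$ of size $\dim C_w/(C_w\cap C_y)$, or a Pfaffian of that size in type $\mathsf D$.

Up to duality in type $\mathsf A$, the variety $P_{I\setminus\{s\}}\backslash G$ parametrizes pairs $C_j\subset C$ with $\dim C_j=j$, for some $0<j<r$. Let $i$ be the position of the $j$-th letter $1$ of $w$. On $Z$ we have $C_j\subseteq D_i$. For $sx$, the space $C_j$ contains the $(j+1)$-th basis vector of $C_x$. So $sx\leq w$ gives $\nu_x(i)>\nu_w(i)$. Consequently $w$ has a subword
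\begin{equation}\label{eq-word}
0\,1^m\,0^{m'}\,1,\qquad m\geq1,\ m'\geq0,
\end{equation}
in which $1^m$ ends at position $i$. We have $\nu_x>\nu_w$ at all its positions except possibly the last. We now define $x'$. In each case, $x\leq x'$ follows from these inequalities, and $\Ccal_{x'}$ is read off from \eqref{eq-rank}.

\smallskip
\emph{Case 1: the type is $\mathsf A$, or \eqref{eq-word} lies in one half of $w$.} Exchange the first and last letters of \eqref{eq-word}. Then $\Ccal_{x'}$ is the cone of maps $k^{m+1}\to k^{m'+1}$ of rank at most one, and $\deg_{x'}\sigma_w\leq2$.

\emph{Case 2: the type is $\mathsf C$, and \eqref{eq-word} crosses the middle.} Together with its mirror image it forms a word $0\,1^a0^b\,|\,1^b0^a\,1$, and $i=r\pm b$. Exchange the first and last letters. Then $\Ccal_{x'}$ is the cone of Lemma \ref{lem-cones}(4), where $z_1$ has size $a+1$ and $z_2$ has $b$ columns. Here $\deg_{x'}\sigma_w=1$.

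\emph{Case 3: the type is $\mathsf D$, and \eqref{eq-word} crosses the middle.} Our choice of $D_r$ forces $i=r$. By parity, $\nu_x(r)\geq\nu_w(r)+2$. So the first half of $w$ ends with $0\,1^a\,0\,1^m$. Replace these two letters $0$ by $1$. Then $\Ccal_{x'}$ consists of the alternating matrices of size $a+m+2$ and rank at most $2$ whose first $a+1$ rows have rank at most one. This is the cone of Lemma \ref{lem-cones}(3), with $\dim V'=m+1$. Here $\deg_{x'}\sigma_w=1$.

\smallskip
In all three cases $x'$ is mild, by Lemmas \ref{lem-mild} and \ref{lem-cones}. Now let $x'<y\leq w$. In Cases 1 and 2, $\Ccal_{x'}$ is smooth away from its vertex, so $X$ is smooth at $y$. In Case 3 we have $\nu_y(r)=\nu_w(r)$. Among the positions $h\leq r$ at which $w$ reads $10$, only the end of $1^a$ can have $\nu_y(h)\neq\nu_w(h)$, and the difference there is at most one. So $\Ccal_y$ is linear, or the product of a vector space and a cone of rank one matrices. As $\deg_y\sigma_w\leq1$, the point $y$ is mild.

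Finally, in each case $\ker z[i]$ varies with the general point $z\in\Ccal_{x'}$, and is constant along rays. So the rational map $C\mapsto C_j=C\cap D_i$ on $P\backslash X$ is not regular at $x'$. By Lemma \ref{lem-schubert}, applied to $I\setminus\{s\}\subseteq I$, we have $sx'\leq w$.
\end{proof}

\section{Singularities of strata}\label{sec-sing}

\subsection{Normal split points}

\begin{theorem}[cf.\ Theorem \ref{thmB}]\label{thm-main}
Assume $p\geq7$. The following are equivalent.
\begin{enumerate}
\item $x$ is separated in $w$.
\item $\Ocal_{Y,x}$ is strongly $F$-regular.
\item $\Ocal_{Y,x}$ is normal and split.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm-sep}, (1) implies (2), and (2) implies (3). Assume that (3) holds and (1) fails.

\smallskip
\emph{Step 1: choice of a point.} By Proposition \ref{prop-bruhat}, $x\leq w$. By Theorem \ref{thm-sep}, condition (S2) fails for $J_w$. Replace $x$ by the element $x'$ of Proposition \ref{prop-mild}. Then (S2) still fails, and (3) still holds, because it is an open $E$-invariant condition and $G_x\subseteq\overline G_{x'}$.

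By Proposition \ref{prop-fiber}, $1$ is a non-isolated point of $\Phi_{I^\flat}$. So $l^{-1}*x$ is a mild point of $X$ for infinitely many $l\in\Omega\cap\Phi_{I^\flat}$. The action $*$ of $L_{I^\flat}$ preserves mildness. Lemma \ref{lem-line} therefore gives a mild point $q\in X\cap G_x$ and $s\in I\setminus I^\flat$ satisfying \eqref{eq-contact}.

Let $u\colon\mathbb G_a\to L_s$ be the root subgroup not contained in $B$. Write $\varphi(u(\varepsilon))=u'(\varepsilon^p)$, and let $\xi$ be the left-invariant derivation attached to the root subgroup $u'$. Since $s\notin I^\flat$, the element $w\varphi(s)$ lies in $\IW$ and exceeds $w$. So $\operatorname{Ad}(w)\xi\notin\operatorname{Lie}P+\operatorname{Ad}(w)\operatorname{Lie}B$, that is, $\xi$ is not tangent to $X$ at $w$. We will prove that $\xi\Id(X)|_X\subseteq\cc(q)$, which contradicts the mildness of $q$.

\smallskip
\emph{Step 2: a family of functions.} Since $q\in G_x$, the ring $\Ocal_{Y,q}$ is split. As $G$ is smooth, we can lift a splitting to a splitting $\psi$ of a neighborhood of $q$ in $G$ which preserves $\Id(Y)$. Let $f\in\Id(X)\subseteq k[G]$, and write
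\[
f_\tau(g)=f(gu'(\tau))=\sum_j\tau^jf_j(g),\qquad f_\tau^{p-1}\,\partial_\tau f_\tau=\sum_j\tau^jh_j.
\]
Thus $f_1=\xi f$. The identity $\partial_\tau(f_\tau^p)=pf_\tau^{p-1}\partial_\tau f_\tau$, read over $\mathbb Z[f_0,f_1,\dots]$, shows that $h_{p-1}$ is the coefficient of $\tau^p$ in $f_\tau^p$. Hence
\[
h_{p-1}=(\xi f)^p\qquad\text{and}\qquad\psi(h_{p-1})=\xi f.
\]
For $\varepsilon\in k$, put
\[
F_\varepsilon=\psi\Big(\big(f_\tau^{p-1}\partial_\tau f_\tau\big)\big|_{\tau=\varepsilon^p}\Big)=\sum_j\varepsilon^j\psi(h_j).
\]

\emph{Step 3: order of vanishing.} Let $X_\varepsilon=Xu'(-\varepsilon^p)$, on which $f_{\varepsilon^p}$ vanishes. By \eqref{eq-contact}, there is $l'\in L$ with $qu'(-\varepsilon^p)\in l'*Z$ and $X\varphi(l')^{-1}=X_\varepsilon$. Let $g\in l'*BwB$ lie in the domain of $\psi$. By Lemma \ref{lem-compare}(1), $f_{\varepsilon^p}\in\Id(Y)+\m_g^{[p]}$. Therefore
\[
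F_\varepsilon\in\psi\Big(\Id(Y)+(\m_g^{p-1})^{[p]}\Big)\subseteq\Id(Y)+\m_g^{p-1}=\Id(X_\varepsilon)+\m_g^{p-1}.
\]
We have $p-1\geq6$, and $(l'*Z)u'(\varepsilon^p)$ is an irreducible subvariety of $X$ through $q$. So, for all $\varepsilon$ in a neighborhood of $0$, the function
\[
g\longmapsto\sum_j\varepsilon^j\,\psi(h_j)\big(gu'(-\varepsilon^p)\big)
\]
on $X$ lies in $\cc(q)$.

Its class in the finite-dimensional space $\Ocal_{X,q}/\cc(q)$ is a regular function of $\varepsilon$, and we have just shown that it vanishes. Since $u'(-\varepsilon^p)\equiv1$ modulo $\varepsilon^p$, its Taylor coefficient of order $p-1$ is the class of $\psi(h_{p-1})=\xi f$. Hence $\xi f|_X\in\cc(q)$, as required.
\end{proof}

\subsection{Rational singularities}\label{sec-rational}
At a normal point which is not separated, $Y$ contains a variety of larger dimension up to high order.

\begin{proposition}\label{prop-thick}
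Assume that $Y$ is normal at $x$ and that $x$ is not separated in $w$. Put $N=(p-1)/\kappa$. There are a point $q\in G_x$ and an irreducible subvariety $X^+\subseteq G$ through $q$, of dimension $\dim Y+1$, such that
\[
\Id(Y)\subseteq\Id(X^+)+\m_q^{N+1}.
\]
\end{proposition}

\begin{proof}
Take $q$ and $s$ from Proposition \ref{prop-fiber} and Lemma \ref{lem-line}, and put $X^+=XP_{\varphi(s)}$. Since $s\notin I^\flat$, it has the stated dimension. By \eqref{eq-contact} and Lemma \ref{lem-compare}(2), every right translate of an element of $\Id(Y)$ by $P_{\varphi(s)}=B\varphi(L_s)$ lies in $\s(X,q)$.

Choose a maximal torus $T'\subseteq B$ fixing $Pq$. Let $\A$ be the corresponding chart of $P\backslash G$ centered at $Pq$, a $B$-translate of some $\A_y$. Let $u'$ be the $T'$-root subgroup of $P_{\varphi(s)}$ not contained in $B$, and $\xi$ its derivation. Then $\Id(Y)$ is contained in the ideal
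\[
\mathfrak t=\{f\in\Ocal_{G,q}\mid \xi^if\in\s(X,q)\text{ for all }i\geq0\}\supseteq\m_q^{[p]}.
\]
Locally $G=P\times\A$. The ideal $\s(X,q)$ is stable under the derivations given by $\operatorname{Lie}P$ acting on the left. These commute with $\xi$, so they preserve $\mathfrak t$. Hence $\mathfrak t$ is generated by $\m_q^{[p]}$ and $\mathfrak t\cap k[\A]$. The latter ideal is $T'$-stable, hence homogeneous. It remains to show that a form $f\in\mathfrak t$ of degree $j\leq N$ vanishes on $X^+$.

Extend $f$ to a section $\sigma$ of $\Ocal(j)$. By the Leibniz rule, all the sections $\xi^i\sigma$ lie in $\s(X,q)\Ocal(j)$. The weight of $\Ocal(j)$ pairs with each coroot to at most $\kappa j\leq p-1$. So Lemma \ref{lem-sections} gives $\xi^i\sigma|_X=0$ for all $i$. The translate of $\sigma$ by $u'(\tau)$ is a polynomial in $\tau$ of degree at most $\kappa j<p$, so it equals $\sum_{i<p}\tau^i\xi^i\sigma/i!$. It therefore vanishes on $X$, and $\sigma$ vanishes on $X^+$.
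\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $x$ is separated in $w$, then $\overline S_w$ is strongly $F$-regular along $S_x$, so it has rational singularities there.

Conversely, let $(A,\p)$ be the local ring of $\overline S_w$ at a generic point of $S_x$, and assume that it has rational singularities. It is normal, so $Y$ is normal at $x$. If $d=0$, then $x=w$ is separated by Theorem \ref{thm-sep}; so assume $d\geq1$. The Brian\c con--Skoda theorem of \cite[Theorem 2.1]{LT} says that the integral closure of $\mathfrak a^d$ lies in $\mathfrak a$ for every ideal $\mathfrak a\subseteq A$. Taking for $\mathfrak a$ a minimal reduction of $\p$, we see that $\p^d$ lies in a parameter ideal.

This inclusion spreads out to a general closed point of the component of $S_x$. After adding local coordinates on $S_x$, we find that $\m^d$ lies in a parameter ideal there. This property passes to smooth covers. Let $q$ and $X^+$ be as in Proposition \ref{prop-thick}, assuming that $x$ is not separated. Choose a point of $S\times_\Xcal G$ lying over our closed point and over $q$. Pulling back $Y$ and $X^+$, we obtain an ideal $\mathfrak q$, generated by lifts of a system of parameters of the pullback of $Y$, with
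\[
\m^d\subseteq\mathfrak q+\Id(Y)\subseteq\mathfrak q+\Id(X^+)+\m^{N+1}.
\]
Since $p>\kappa d$, we have $N\geq d$. By Nakayama's lemma, $\mathfrak q$ is $\m$-primary on the pullback of $X^+$. But the dimension of that pullback exceeds the number of generators of $\mathfrak q$, a contradiction.
\end{proof}

\end{document}
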